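\documentclass{article}
\usepackage[totalwidth=460pt, totalheight=680pt]{geometry}
\usepackage{amsfonts,amsmath,amsthm}
\usepackage{booktabs}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{observation}{Observation}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\chiP}{\chi_{\mathrm{path}}}
\newcommand{\chiC}{\chi_{\mathrm{cycle}}}

\title{On Splitting Paths Fairly by Sharing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Indivisible items lie on a path and are to be divided among $q$~agents so that
no agent receives two items at distance less than~$q$. If all items are handed
out, then dealing them in turn is the only option, however unfair it may be.
We show that letting a few items be \emph{shared} removes this obstacle. For
any $m$~additive measures, sharing $m(q-1)$~items suffices to make all bundles
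exactly equal, and this number is optimal. As a consequence, we prove the
conjecture of Alishahi and Meunier on fair splittings of colored paths for
every~$q$; it was known for powers of two. The same argument determines the
chromatic number of the $r$-uniform Kneser hypergraph of almost $r$-stable sets
for every~$r$. For the cyclic counterpart, we prove the formula conjectured by
Ziegler and by Alon, Drewnowski, and \L uczak whenever the cycle is long enough,
and up to one color in all remaining cases.
\end{abstract}

\section{Introduction}

Many allocation tasks come with the rule that one agent must not receive two
items that are too close to each other. The items may be shifts, time slots on
a machine, or radio frequencies. Such a rule can leave no room for fairness.
Without it, Alon's necklace theorem~\cite{Alo87} says that $m(q-1)$~cuts
suffice to divide a string of beads of $m$~types evenly among $q$~agents. We
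show that the same number of exceptional items suffices under the strictest
distance rule that still allows all items to be allocated.

As an example, consider $q$~doctors who cover a sequence of night shifts and
need $q-1$~free nights between two duties. If every night goes to a single
doctor, then any $q$~consecutive nights go to different doctors, so the roster
is periodic. With seven doctors, one of them works every Saturday. The
hospital would like to balance Saturdays, public holidays, and the expected
workload. It can exempt some nights from the rule and have them covered
jointly. How many such nights does it need, and does their number grow with the
length of the roster?

\paragraph*{Model of sharing allocation.}
The items are the numbers $1,\dots,n$, and a set of items is
\emph{$q$-stable} if any two of its elements differ by at least~$q$ (formal
definitions are in Section~\ref{sec:prelim}). Each agent owns a $q$-stable set.
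The other items form a pool and may be shared.

We take the language of sharing from Bredereck, Kaczmarczyk, Luo, Niedermeier, and
Sachse~\cite{BKLNS21}. They repair an allocation of indivisible resources by a
bounded amount of sharing, under the principle that no agent gives up what it
holds. Their model is algorithmic, and a resource there is used in full by two
neighbors. We use none of their theorems, and our shared items are divided into
fractions. Both models have a protected allocation with a bounded
amount of sharing on top of it. We study the \emph{space of all} such
allocations and show that each additional shared item raises a lower bound on
its topological connectivity by one. All our results follow from this.

\paragraph*{Related work.}
Aharoni et al.~\cite{AABCKLZ17} showed that a path whose vertices are
partitioned into classes has an independent set containing almost half of each
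class. Alishahi and Meunier~\cite{AM17} found two disjoint such sets that
together miss just one vertex per class. They conjectured a version with
$q$~disjoint $q$-stable sets (Theorem~\ref{thm:AM} below) and proved that its
validity for two values of~$q$ implies its validity for their product. This
settles powers of two. Black et al.~\cite{BCFPS20} developed a topological
framework for splittings into independent sets and obtained relaxed statements
for prime powers. To our knowledge, the conjecture itself has been open for
every~$q$ that is not a power of two. Without the distance rule, dividing few
items to reach a consensus is well understood~\cite{GHIMS22}. Conflicts between
items have also been studied for other fairness notions~\cite{HH22}.

A companion question concerns Kneser hypergraphs. Alon, Frankl, and
Lov\'asz~\cite{AFL86} proved that, for $n\ge rk$, exactly
$\lceil (n-r(k-1))/(r-1)\rceil$ colors are needed to color the $k$-subsets
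of~$[n]$ without $r$~pairwise disjoint sets of one color. Ziegler~\cite{Zie02}
and Alon, Drewnowski, and \L uczak~\cite{ADL09} conjectured that the same number
is needed if one colors only the sets that are $r$-stable on the $n$-cycle. The
case $r=2$ is Schrijver's theorem~\cite{Sch78}, and powers of two are settled
in~\cite{ADL09}. Sets that are stable only on the path are called \emph{almost
stable}. Meunier~\cite{Meu11} obtained the formula for almost $2$-stable sets and
every~$r$, and he extended the conjecture to gaps $s\ge r$. Frick~\cite{Fri20}
and Daneshpajouh~\cite{Dan} treated gaps that are smaller than~$r$ by a constant
factor. For graphs, that is, for $r=2$, Chen~\cite{Che17} settled the path for
all gaps, and Jonsson~\cite{Jon12} settled long cycles for $s\ge4$. For gap~$r$
and general~$k$, we know of no earlier proof of the formula, on paths or on long
cycles, unless $r$ is a power of two.

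Some parts of our proofs are standard. Equivariant test maps for a prime number
of agents go back to~\cite{BSS81,Alo87,AFL86}, and passing from primes to their
products follows~\cite{Alo87,AFL86,ADL09,AM17}. Our exchange step is the one
behind greedy interval scheduling. For a single agent, an algebraic relative of
it is the linear resolution of spread Veronese ideals~\cite{EHQ19}. For long
cycles, we show that most color classes are unions of stars, in the spirit
of~\cite{Jon12}.

\paragraph*{Our contributions.}
The main new ingredient is Lemma~\ref{lem:connected}: the allocations in which
all but $d$~items are picked in rounds, subject to the distance rule, form a
$(d-1)$-connected space. It yields an exact consensus splitting with the optimal
number of shared items (Theorem~\ref{thm:consensus}) and the conjecture of
Alishahi and Meunier in full (Theorem~\ref{thm:AM}). It also yields the
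chromatic number of almost $r$-stable Kneser hypergraphs for all parameters
(Theorem~\ref{thm:path}).

On cycles, we do not settle the conjecture of Ziegler and of Alon, Drewnowski,
and \L uczak completely. We prove it for all $r$ and~$k$ once $n$ is sufficiently
large, and we show that it is never off by more than one color
(Theorem~\ref{thm:cycle}). Table~\ref{tab:results} gives an overview.

\begin{table}[t]
\centering
\begin{tabular}{llll}
\toprule
problem & known before & here & \\
\midrule
fair $q$-stable splitting of paths & $q$ a power of two \cite{AM17}
 & all $q$ & Thm.~\ref{thm:AM}\\
$r$-stable Kneser, path & $r$ a power of two \cite{ADL09}
 & all $r,k,n$ & Thm.~\ref{thm:path}\\
$r$-stable Kneser, cycle & $r$ a power of two \cite{ADL09}
 & all $r,k$ and large $n$ & Thm.~\ref{thm:cycle}\\
 & & all $r,k,n$, up to one color & Thm.~\ref{thm:cycle}\\
\bottomrule
\end{tabular}
\caption{Main results. Here $q$ is the number of agents, $r$ is the uniformity
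of the hypergraph, $k$ is the size of the colored sets, and $n$ is the number of
items.}
\label{tab:results}
\end{table}

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$. A set $S\subseteq[n]$ is \emph{$s$-stable} if
$|t-t'|\ge s$ for all distinct $t,t'\in S$. It is \emph{cyclically $s$-stable}
if, moreover, $|t-t'|\le n-s$ for all such $t,t'$. We use the following
observation to combine results for different numbers of agents.

\begin{observation}\label{obs:product}
If $T=\{t_1<\dots<t_\ell\}$ is $s$-stable and $I\subseteq[\ell]$ is
$s'$-stable, then $\{t_i: i\in I\}$ is $ss'$-stable.
\end{observation}

\subsection{Sharing Model}

The \emph{items} are the elements of~$[n]$ and the \emph{agents} are the
elements of~$[q]$, where $q\ge2$. Let $\Delta\subset\R^q$ be the standard
simplex, with vertices $e_1,\dots,e_q$.

\begin{definition}
A \emph{sharing allocation} is a tuple $y=(y_1,\dots,y_n)$ of points
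of~$\Delta$, where the coordinate~$y_{t,a}$ is the fraction of item~$t$ that goes
to agent~$a$. Agent~$a$ \emph{owns} item~$t$ if $y_t=e_a$.
\end{definition}

A \emph{measure} is a function $u\colon[n]\to\R$, and we write
$u(S)=\sum_{t\in S}u(t)$. The \emph{value} of the bundle of agent~$a$ under~$u$
is $\sum_t y_{t,a}u(t)$.

\subsection{Picking Sequences}

The protected part of an allocation will be described as follows.

\begin{definition}\label{def:picking}
Consider a list of \emph{picks} $(t_1,a_1),\dots,(t_h,a_h)$ with items
$t_1<\dots<t_h$ and agents $a_1,\dots,a_h$. Cut it into consecutive
\emph{rounds} of $q$~picks each, where the last round may be incomplete. The
list is a \emph{picking sequence} of length~$h$ if
\begin{enumerate}
\item[(P1)] no agent picks twice in one round, and
\item[(P2)] any two items picked by the same agent differ by at least~$q$.
\end{enumerate}
\end{definition}

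The order of the agents may change from round to round. In a picking sequence of
length~$h$, each agent picks a $q$-stable set of size $\lfloor h/q\rfloor$ or
$\lceil h/q\rceil$.

\begin{definition}
For $0\le K\le n$, let $Y_K$ be the set of sharing allocations~$y$ for which there
is a picking sequence of length~$K$ with $y_t=e_a$ for each of its
picks~$(t,a)$.
\end{definition}

Thus, $K$~items stay with their owners, while the other $n-K$~items may be shared
in any way. The set~$Y_K$ is a union of faces of the polytope
$\Delta\times\dots\times\Delta$, and it is invariant under renaming the agents.

\subsection{Useful Tools}

For $d\ge0$, a space is \emph{$d$-connected} if it is nonempty and every
continuous map into it from a sphere of dimension at most~$d$ is null-homotopic.
As usual, $(-1)$-connected means nonempty, and $d$-connectedness is no
restriction for $d\le-2$. We need two classical facts.

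\begin{lemma}[Gluing lemma; see {\cite[Lemma~10.3]{Bjo95}}]\label{lem:glue}
Let $X$ and $X'$ be subcomplexes of a finite polyhedral complex. If both are
$d$-connected and $X\cap X'$ is $(d-1)$-connected, then $X\cup X'$ is
$d$-connected.
\end{lemma}

\begin{lemma}[Dold \cite{Dol83}; see {\cite[Section~6.2]{Mat03}}]\label{lem:dold}
Let a nontrivial finite group act on a $d$-connected space~$X$, and let it act
freely on a sphere~$S$ of dimension at most~$d$. Then there is no continuous
equivariant map $X\to S$.
\end{lemma}

\section{Balancing Bundles by Sharing}\label{sec:balance}

We first address the question from the introduction, which we formalize as
follows.

\begin{definition}\label{def:splitting}
A \emph{stable consensus splitting} for measures $u_1,\dots,u_m$ consists of a
partition of~$[n]$ into sets $B_1,\dots,B_q$ and a \emph{pool}~$R$, together with
a sharing allocation, such that
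\begin{enumerate}
\item each $B_a$ is $q$-stable, and agent~$a$ owns all of its items,
\item the sizes of $B_1,\dots,B_q$ differ by at most one, and
\item for every~$j$, each bundle has value $u_j([n])/q$ under~$u_j$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:consensus}
Let $q\ge2$, $m\ge1$, and $n\ge m(q-1)$. Any $m$~measures on~$[n]$ admit a
stable consensus splitting whose pool has exactly $m(q-1)$~items.
\end{theorem}

No smaller pool works in general. If the measures are the indicator functions of
$m$~disjoint sets of size~$q-1$, then each agent must get value $(q-1)/q<1$ from
each set, so none of these $m(q-1)$~items can be owned.

The idea of the proof is to go through the items from left to right. At every
item, some agent is allowed to pick it, and picking it never does harm. These two
facts make $Y_K$ highly connected, after which Lemma~\ref{lem:dold} provides a
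balanced point.

\subsection{The Space of Sharing Allocations}

Let $P$ be a picking sequence whose items are at most~$t$, where $0\le t<n$. Call
agent~$a$ \emph{eligible} for $(P,t)$ if appending $(t+1,a)$ to~$P$ gives a
picking sequence, which we then denote by~$P+a$. The \emph{current round} is the
round to which the next pick after~$P$ belongs.

\begin{lemma}\label{lem:exchange}
\begin{enumerate}
\item[(a)] Some agent is eligible for $(P,t)$.
\item[(b)] Let $a$ be eligible, and let $P'$ be a picking sequence that properly
extends~$P$ and whose new items all exceed~$t+1$. Then $P+a$ can be extended to
a picking sequence as long as~$P'$ by appending only picks of~$P'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) An agent that is not eligible has picked in the current round or has picked
one of the items $t-q+2,\dots,t$. In both cases, it has made one of the last
$q-1$~picks of~$P$. Hence, at most $q-1$~agents are not eligible.

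(b) Since $a$ is eligible, it has no pick of~$P$ in the current round. First
suppose that $P'$ has a pick $(t',a)$ in the current round. Delete this pick and
insert $(t+1,a)$ directly after~$P$. Every round involves the same agents as
before, so (P1) holds. The new pick satisfies (P2) with respect to the earlier
picks of~$a$ by eligibility, and with respect to the later ones because
$t+1<t'$.

Otherwise, the current round of~$P'$ misses~$a$. It is therefore incomplete and
contains all new picks of~$P'$. Delete the last pick of~$P'$ and insert $(t+1,a)$
directly after~$P$. All picks after~$P$ still lie in the current round, and
$(t+1,a)$ is the only one made by~$a$. So (P1) and (P2) hold.
\end{proof}

\begin{lemma}\label{lem:connected}
For $0\le K\le n$, the space $Y_K$ is $(n-K-1)$-connected.
\end{lemma}

\begin{proof}
Fix~$K$. Let $0\le t\le n$, and let $P$ be a picking sequence of length $h\le K$
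whose items are at most~$t$. Define $Y(P,t)$ as the set of tuples
$(y_{t+1},\dots,y_n)$ of points of~$\Delta$ for which $P$ can be extended to a
picking sequence of length~$K$ by picks $(t',a)$ with $t'>t$ and $y_{t'}=e_a$.
This set is a union of faces of a product of simplices. Put
\[
 d=(n-t)-(K-h).
\]
We show by induction on $n-t$ that $Y(P,t)$ is $(d-1)$-connected. The lemma is
the case where $P$ is empty and $t=0$.

If $d<0$, then there is nothing to prove. If $h=K$, then $Y(P,t)$ is the whole
product, which is contractible. So assume that $n-t\ge K-h\ge1$. Let $A$ be the
set of agents that are eligible for $(P,t)$, and put
\[
 X_0=Y(P,t+1),\qquad X_a=Y(P+a,t+1)\quad\text{for } a\in A .
\]
An extension of~$P$ either skips item~$t+1$ or begins with a pick $(t+1,a)$ for
some $a\in A$. Thus,
\begin{equation}\label{eq:decomp}
 Y(P,t)=(\Delta\times X_0)\ \cup\ \bigcup_{a\in A}\bigl(\{e_a\}\times X_a\bigr).
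\end{equation}
By induction, $X_0$ is $(d-2)$-connected and each~$X_a$ is $(d-1)$-connected. By
Lemma~\ref{lem:exchange}, the set~$A$ is nonempty and $X_0\subseteq X_a$ for all
$a\in A$.

Fix $a\in A$. Moving the first factor along a straight line to~$e_a$ is a
deformation retraction of $(\Delta\times X_0)\cup(\{e_a\}\times X_a)$ onto
$\{e_a\}\times X_a$. So this union is $(d-1)$-connected. Now add the remaining
sets $\{e_b\}\times X_b$ of~\eqref{eq:decomp} one at a time. Each is
$(d-1)$-connected and meets the union built so far exactly in
$\{e_b\}\times X_0$, which is $(d-2)$-connected. By Lemma~\ref{lem:glue}, the
union remains $(d-1)$-connected.
\end{proof}

Let $\sigma$ shift the agents cyclically, that is,
$(\sigma y)_{t,a+1}=y_{t,a}$, with agents taken modulo~$q$.

\begin{lemma}\label{lem:equalize}
Let $q$ be prime, $m\ge1$, and $0\le K\le n-m(q-1)$. For $j\in[m]$ and
$a\in[q]$, let $f_{j,a}\colon Y_K\to\R$ be continuous with
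$f_{j,a+1}(\sigma y)=f_{j,a}(y)$. Then some $y\in Y_K$ satisfies
$f_{j,1}(y)=\dots=f_{j,q}(y)$ for all~$j$.
\end{lemma}

\begin{proof}
Let $W$ be the space of real $m\times q$ matrices whose rows sum to zero. The
group~$\Z_q$ acts on~$W$ by shifting columns. Only the zero matrix is fixed, and
$q$ is prime, so the action is free on the unit sphere~$S$ of~$W$. This sphere
has dimension $m(q-1)-1$.

Subtract from each row of the matrix $(f_{j,a}(y))$ its mean. If the lemma
fails, then the result is never zero, and normalizing it gives a continuous
equivariant map $Y_K\to S$. By Lemma~\ref{lem:connected}, the space~$Y_K$ is
$(m(q-1)-1)$-connected. This contradicts Lemma~\ref{lem:dold}.
\end{proof}

We can now prove the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:consensus}]
We use induction on~$q$. If $q$ is prime, then apply Lemma~\ref{lem:equalize}
with $K=n-m(q-1)$ and $f_{j,a}(y)=\sum_t y_{t,a}u_j(t)$. Take a picking sequence
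witnessing that the resulting allocation lies in~$Y_K$. Let $B_a$ be the set of
items picked by~$a$, and let $R$ consist of the other items. This is the desired
splitting.

Now let $q=q_1q_2$ with $q_1,q_2\ge2$, and form $q_1$~groups of $q_2$~agents each.
Apply the theorem for~$q_1$, with the groups as agents. We obtain $q_1$-stable
sets $C_1,\dots,C_{q_1}$ and a pool~$R_0$ of size $m(q_1-1)$. Each~$C_i$ has size
$\ell$ or $\ell+1$, where $\ell=\lfloor(n-m(q_1-1))/q_1\rfloor$. Since
\begin{equation}\label{eq:count}
 m(q-1)=m(q_1-1)+q_1\,m(q_2-1),
\end{equation}
we have $\ell\ge m(q_2-1)$. So we can apply the theorem for~$q_2$ to each~$C_i$,
with its items numbered in increasing order, and divide~$C_i$ among the members
of group~$i$. This creates a pool~$R_i$ of size $m(q_2-1)$. In addition, divide
the fractions of the items of~$R_0$ held by group~$i$ equally among its members.

Every agent now has a $1/q_2$~fraction of the value of its group, that is,
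$u_j([n])/q$, under each~$u_j$. By~\eqref{eq:count}, the pool
$R_0\cup\dots\cup R_{q_1}$ has size $m(q-1)$. The sets~$B_a$ are $q$-stable by
Observation~\ref{obs:product}. Finally, with $\ell'=\ell-m(q_2-1)$, their sizes
lie between $\lfloor\ell'/q_2\rfloor$ and
$\lceil(\ell'+1)/q_2\rceil=\lfloor\ell'/q_2\rfloor+1$.
\end{proof}

\subsection{Balancing Bundles for Colored Paths}

Discarding the pool gives a statement about indivisible items only. It is the
conjecture of Alishahi and Meunier~\cite{AM17}.

\begin{theorem}\label{thm:AM}
Let $q\ge2$, and let $[n]$ be partitioned into sets $V_1,\dots,V_m$ of size at
least~$q-1$. Then there are pairwise disjoint $q$-stable sets $B_1,\dots,B_q$
whose sizes differ by at most one, which cover all but exactly $q-1$~items of
each~$V_j$, and which satisfy
\[
 |B_a\cap V_j|\ \ge\ \left\lfloor\frac{|V_j|+1}{q}\right\rfloor-1
 \qquad\text{for all } a\in[q] \text{ and } j\in[m].
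\]
\end{theorem}

\begin{proof}
Put $k_j=\lfloor(|V_j|+1)/q\rfloor-1\ge0$. Choose $V_j'\subseteq V_j$ of size
$qk_j+q-1$, and let $u_j$ be its indicator function. Take the splitting of
Theorem~\ref{thm:consensus}. Each bundle has value $|V_j'|/q<k_j+1$ under~$u_j$,
so $|B_a\cap V_j'|\le k_j$ for all~$a$. It follows that $|R\cap V_j'|\ge q-1$ for
all~$j$. Since $|R|=m(q-1)$, all these inequalities are tight, and $R$ has no
other items. Hence, $|R\cap V_j|=q-1$ and
$|B_a\cap V_j|\ge|B_a\cap V_j'|=k_j$.
\end{proof}

\section{Bounding Chromatic Numbers by Sharing}\label{sec:kneser}

Lemma~\ref{lem:equalize} does not require the functions to be linear. We now use
this freedom for the following coloring problem.

\begin{definition}
Let $r\ge2$ and $k,s\ge1$. A coloring of a family of $k$-sets is \emph{proper} if
no $r$~pairwise disjoint sets have the same color. Let $\chiP(n,k,r,s)$ and
$\chiC(n,k,r,s)$ be the least number of colors in a proper coloring of the
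$s$-stable and of the cyclically $s$-stable $k$-subsets of~$[n]$, respectively.
Put
\[
 c(n,k,r,s)=\left\lceil\frac{n-s(k-1)}{r-1}\right\rceil .
\]
When $s=r$, we omit the last argument.
\end{definition}

\begin{observation}\label{obs:upper}
If $n>s(k-1)$, then $\chiC(n,k,r,s)\le\chiP(n,k,r,s)\le c(n,k,r,s)$.
\end{observation}

\begin{proof}
The smallest element of an $s$-stable $k$-set~$F$ is at most $n-s(k-1)$. Give~$F$
the color $\lceil\min F/(r-1)\rceil$. Among any $r$~sets of one color, two have
the same smallest element.
\end{proof}

\subsection{Chromatic Numbers for Paths}

\begin{theorem}\label{thm:path}
For all $r\ge2$, $k\ge1$, and $n>r(k-1)$, we have $\chiP(n,k,r)=c(n,k,r)$.
\end{theorem}

\begin{proof}
By Observation~\ref{obs:upper}, it suffices to prove the following statement for
every $r\ge2$.
\begin{quote}
$(\ast_r)$\quad For all $k,m\ge1$ and $n\ge r(k-1)+m(r-1)+1$, every coloring of
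the $r$-stable $k$-subsets of~$[n]$ with $m$~colors has $r$~pairwise disjoint sets
of one color.
\end{quote}

Let $r$ be prime. Take $q=r$ agents and $K=r(k-1)+1\le n-m(r-1)$. For a color~$j$
and an agent~$a$, define
\[
 f_{j,a}(y)=\max_{F\text{ of color }j}\ \min_{t\in F}\
 \max\{y_{t,a}-\tfrac12,\,0\},
\]
where the maximum over an empty color class is zero. Let $y\in Y_K$ be given by
Lemma~\ref{lem:equalize}. In a picking sequence of length~$K$, some agent~$a$
picks $k$~items. They form an $r$-stable set, say of color~$j$. Then
$f_{j,a}(y)=\frac12$, and therefore $f_{j,b}(y)=\frac12$ for every agent~$b$. So
each agent~$b$ has a set~$F_b$ of color~$j$ with $y_{t,b}>\frac12$ for all
$t\in F_b$. No two agents can each hold more than half of the same item, so the
sets~$F_b$ are pairwise disjoint.

Now let $r=r_1r_2$ with $r_1,r_2\ge2$, and assume $(\ast_{r_1})$ and
$(\ast_{r_2})$. Put $k'=r_1(k-1)+m(r_1-1)+1$. Let $T$ be an $r_2$-stable
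$k'$-subset of~$[n]$. By Observation~\ref{obs:product}, our coloring induces a
coloring of the $r_1$-stable $k$-subsets of~$[k']$, viewed as subsets of~$T$. By
$(\ast_{r_1})$, the set~$T$ contains $r_1$~pairwise disjoint $r$-stable $k$-sets
of one color. Give~$T$ such a color. Since
\[
 r_2(k'-1)+m(r_2-1)+1=r(k-1)+m(r-1)+1\le n,
\]
statement $(\ast_{r_2})$ provides $r_2$~pairwise disjoint sets~$T$ of one color.
Together they contain $r$~pairwise disjoint $k$-sets of that color.
\end{proof}

For $n\ge rk$, the same number of colors suffices for all
$k$-sets~\cite{AFL86}. Hence, $\chiP(n,k,r,s)=c(n,k,r)$ also holds for every gap
$s\le r$ in that range.

\subsection{Chromatic Numbers for Cycles}

The conjecture of~\cite{Zie02,ADL09} states that $\chiC(n,k,r)=c(n,k,r)$ for all
$n\ge rk$.

\begin{theorem}\label{thm:cycle}
Let $r\ge2$ and $k\ge1$.
\begin{enumerate}
\item[(a)] For all $n\ge rk$, we have $c(n,k,r)-1\le\chiC(n,k,r)\le c(n,k,r)$.
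\item[(b)] There is $n_0=n_0(k,r)$ such that $\chiC(n,k,r)=c(n,k,r)$ for all
$n\ge n_0$.
\end{enumerate}
\end{theorem}

Deleting $r-1$~consecutive items turns the cycle into a path and lowers the
bound by one. For part~(b), we show that on a long cycle these items can be
chosen so that deleting them also saves a color. The following lemma describes
the color classes.

Fix $k\ge2$ and a proper coloring of some family of $k$-subsets of~$[n]$. Call an
item \emph{heavy} for color~$j$ if it lies in more than $rk\,n^{k-2}$ sets of
color~$j$. Let $H_j$ be the set of these items.

\begin{lemma}\label{lem:heavy}
For every color~$j$, the following hold.
\begin{enumerate}
\item[(a)] We have $|H_j|\le r-1$. If $|H_j|=r-1$, then every set of color~$j$
meets~$H_j$.
\item[(b)] At most $(rk)^2n^{k-2}$ sets of color~$j$ are disjoint from~$H_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If the claim fails, then there are $r$~pairwise disjoint sets, each of which
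is a single heavy item or a set of color~$j$. We replace the single items one at
a time. For such an item~$v$, the other $r-1$~sets contain fewer than $rk$~items,
and each of those lies together with~$v$ in at most $n^{k-2}$ sets. So some set
of color~$j$ contains~$v$ and avoids the other $r-1$~sets, and we replace~$v$ by
it. We end with $r$~pairwise disjoint sets of color~$j$, a contradiction.

(b) Among the sets of color~$j$ that avoid~$H_j$, take a maximal pairwise
disjoint family. It has at most $r-1$~members. Its union consists of fewer than
$rk$~items, none of them heavy, and it meets every set of color~$j$ that
avoids~$H_j$. The bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cycle}]
(a) Every $r$-stable subset of $[n-r+1]$ is cyclically $r$-stable in~$[n]$. By
Theorem~\ref{thm:path},
\[
 \chiC(n,k,r)\ge\chiP(n-r+1,k,r)=c(n,k,r)-1 .
\]
The upper bound is Observation~\ref{obs:upper}.

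(b) For $k=1$, the two notions of stability coincide. Let $k\ge2$, and fix a
proper coloring with $m=\chiC(n,k,r)$ colors. By Observation~\ref{obs:upper}, we
have $m(r-1)\le n$. All asymptotic notation refers to $n\to\infty$ with $k$
and~$r$ fixed.

Let $U$ be the set of items that are heavy for no color. Taking every $r$th item
of~$U$ gives a cyclically $r$-stable set of size $\lfloor|U|/r\rfloor$. Each of
its $k$-subsets is colored and avoids all sets~$H_j$. By
Lemma~\ref{lem:heavy}(b),
\[
 \binom{\lfloor|U|/r\rfloor}{k}\le m\,(rk)^2n^{k-2}\le(rk)^2n^{k-1},
\]
and thus $|U|=o(n)$.

Call a color~$j$ \emph{full} if $|H_j|=r-1$, and let $m'$ be the number of colors
that are not full. By Lemma~\ref{lem:heavy}(a),
\[
 n-|U|\le\sum_j|H_j|\le m(r-1)-m'\le n-m',
\]
so $m'\le|U|$. Let $H$ be the union of the sets~$H_j$ over all full colors. At
most $|U|+(r-2)m'=o(n)$ items lie outside~$H$. For large~$n$, the set~$H$
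therefore contains $r-1$~consecutive items. After rotating the cycle, we may
assume that these are $n-r+2,\dots,n$.

We now color the $r$-stable $k$-subsets of $[n-r+1]$ with $m-1$~colors. Let
$f=m-m'$ be the number of full colors. The set $H\cap[n-r+1]$ has at most
$(f-1)(r-1)$~items. Divide it into $f-1$~parts of size at most~$r-1$, and
introduce a new color for each part. A set that meets~$H$ receives the color of
some part that it meets. A set that avoids~$H$ keeps its old color, which is not
full by Lemma~\ref{lem:heavy}(a). A part of size at most~$r-1$ cannot meet
$r$~pairwise disjoint sets, so this coloring is proper. It uses at most
$(f-1)+m'=m-1$ colors. Theorem~\ref{thm:path} gives $m-1\ge c(n,k,r)-1$, as
required.
\end{proof}

\section{Extensions}\label{sec:extension}

So far, the required gap was equal to the number of agents. We now allow wider
gaps. We first state the result and then describe how the proofs change.

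\subsection{Extension: Wider Gaps}

Meunier~\cite{Meu11} conjectured that $\chiC(n,k,r,s)=c(n,k,r,s)$ whenever
$s\ge r$ and $n\ge sk$. The next theorem covers, in particular, every prime~$r$
with any gap $s\ge r$, and every~$r$ with a gap that is a multiple of~$r$.

\begin{theorem}\label{thm:wide}
Let $s\ge r\ge2$ and $k\ge1$. Suppose that $r/p$ divides~$s$ for some prime
divisor~$p$ of~$r$. Then
\begin{enumerate}
\item[(a)] $\chiP(n,k,r,s)=c(n,k,r,s)$ for all $n>s(k-1)$, and
\item[(b)] $\chiC(n,k,r,s)=c(n,k,r,s)$ for all sufficiently large~$n$.
\end{enumerate}
\end{theorem}

\subsection{Modifications of the Proofs}

Let $s\ge q$ and $g=s-q$. In Definition~\ref{def:picking}, require distance at
least~$s$ in (P2), and add the condition
\begin{enumerate}
\item[(P3)] items picked in different rounds differ by more than~$g$.
\end{enumerate}
Eligibility, $Y_K$, and $Y(P,t)$ now refer to these sequences. Call $(P,t)$
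\emph{ready} if $P$ has no complete round, or if the last item of its last
complete round is at most $t-g$.

\paragraph{Lemma~\ref{lem:exchange} for ready pairs.}
For part~(a), if $P$ has no complete round, then any agent that has not yet
picked is eligible. Otherwise, let $a$ be the agent whose last pick is earliest,
say at item~$t_a$. This pick lies in the last complete round. The items
$t_a+1,\dots,t$ include picks of all $q-1$~other agents. They also include the
$g$~items that follow the last complete round, and these are not picked. Hence,
$t+1-t_a\ge q+g=s$, so (P2) holds for the pick $(t+1,a)$. Condition~(P3) holds by
readiness, and (P1) holds because $a$ has not picked in the current round.

For part~(b), the exchange leaves every other retained pick in its round. It
either moves a pick of~$a$ to an earlier item within its round or inserts a pick
into the last round. Conditions involving earlier rounds hold by eligibility,
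and distances to later rounds only grow.

\paragraph{Lemma~\ref{lem:connected} for wider gaps.}
Let $\rho$ be the number of multiples of~$q$ strictly between $h$ and~$K$. We
claim that $Y(P,t)$ is $(d-1)$-connected for every ready pair, where now
\[
 d=(n-t)-(K-h)-g\rho .
\]
Assume again that $d\ge0$ and $h<K$. The pair $(P,t+1)$ is ready, so $X_0$ is
$(d-2)$-connected. For $X_a$ there are three cases. If $h+1=K$, then $X_a$ is
contractible. If $h+1<K$ is not a multiple of~$q$, then $(P+a,t+1)$ is ready and
has the same value of~$d$. In the remaining case, the new pick completes a round
and $\rho\ge1$. Then $d\ge0$ implies $t+1+g\le n$, and the next $g$~items cannot
be picked. So $X_a$ is the product of $g$~simplices and $Y(P+a,t+1+g)$. The
latter belongs to a ready pair with the same value of~$d$, because $\rho$ drops
by one. In all cases, $X_a$ is $(d-1)$-connected, and the rest of the proof is
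unchanged.

\paragraph{Proof of Theorem~\ref{thm:wide}(a).}
Let $n\ge s(k-1)+m(r-1)+1$. We show that no coloring with $m$~colors is proper.
Suppose first that $r$ is prime, and take $q=r$ and $K=r(k-1)+1$. For the empty
sequence we have $\rho=k-1$ and $d=n-s(k-1)-1\ge m(r-1)$. Thus, $Y_K$ is
$(m(r-1)-1)$-connected. Together with invariance under~$\sigma$, this is all that
the proof of Lemma~\ref{lem:equalize} uses. The prime case of
Theorem~\ref{thm:path} now applies to $s$-stable sets.

Otherwise, write $r=pr_2$ and $s=s_1r_2$, where $s_1\ge p$. Repeat the product
step of Theorem~\ref{thm:path} with $k'=s_1(k-1)+m(p-1)+1$. Inside each set~$T$,
use the prime case for $p$ and gap~$s_1$. For the sets~$T$ themselves, use
$(\ast_{r_2})$, which applies since
$r_2(k'-1)+m(r_2-1)+1=s(k-1)+m(r-1)+1$. \qed

\paragraph{Proof of Theorem~\ref{thm:wide}(b).}
Follow the proof of Theorem~\ref{thm:cycle}(b), taking every $s$th item of~$U$.
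Again, only $o(n)$~items lie outside~$H$. Let $\ell=\lceil(s-1)/(r-1)\rceil$ and
$L=\ell(r-1)$. For large~$n$, the set~$H$ contains $L$~consecutive items, which we
may assume to be the last ones. Since $L\ge s-1$, every $s$-stable subset of
$[n-L]$ is cyclically $s$-stable in~$[n]$. The rest of~$H$ fits into
$f-\ell$~parts of size at most $r-1$, so the recoloring uses at most
$m-\ell$~colors. Part~(a) gives
$m-\ell\ge c(n-L,k,r,s)=c(n,k,r,s)-\ell$. \qed

\section{Conclusion}

Allowing a few items to be shared turns a rigid set of periodic allocations into
a highly connected space. This settles the fair splitting problem for paths and
the Kneser problem for almost $r$-stable sets, for any number of agents. Several
questions remain.

\paragraph{Short cycles.}
The conjecture of~\cite{Zie02,ADL09} remains open for $n<n_0(k,r)$ when $r$ is not
a power of two. By Theorem~\ref{thm:cycle}, only one color is in question.
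Lemma~\ref{lem:exchange}(b) does not carry over to the cycle, because moving an
agent's first pick to the left can create a conflict with its last pick.

\paragraph{Other gaps.}
The divisibility condition in Theorem~\ref{thm:wide} comes only from the product
step. The first pair that it excludes is $r=4$ and $s=5$. It would be interesting
to remove the condition.

\paragraph{Finding the splitting.}
Our proofs do not give efficient algorithms. Closely related search problems for
two agents are PPA-complete~\cite{Hav22}. We do not know how much the pool has to
be enlarged before a stable consensus splitting can be found in polynomial time.

\end{document}
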